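\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ff}{\mathbf{f}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp spectral fourth moments]{Sharp bounds and asymptotics for spectral fourth moments of Hecke--Maa\ss{} cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
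We show that the fourth moment of the Hecke--Maa\ss{} cusp forms of fixed level with spectral parameter in $[T,2T]$ is $O(T^2\log^2T)$ at every point of the upper half plane, and that this order is attained exactly at the CM points. At these points, we prove an asymptotic formula with a power saving. It holds in every spectral window of length at least $T^{1/3+\epsilon}$ and in almost every window of length $T^{\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}

Fix $q\in\mathbb{N}$ and give $\Gamma_0(q)\backslash\Hb$ its invariant probability measure. Let $\mathcal{B}(q)$ be an orthonormal basis of the cuspidal subspace of $L^2(\Gamma_0(q)\backslash\Hb)$ made up of joint eigenfunctions of $\Delta=-y^2(\partial_x^2+\partial_y^2)$ and of the Hecke operators $T_\ell$ with $(\ell,q)=1$. The Laplace eigenvalue of $\varphi\in\mathcal{B}(q)$ is written $\frac14+t_\varphi^2$. Our subject is the moment
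\[
\mathcal{M}(z,T)=\sum_{\substack{\varphi\in\mathcal{B}(q)\\ T\le t_\varphi\le 2T}}|\varphi(z)|^4,
\]
which has $\asymp T^2$ terms. Chamizo \cite[Conjecture~1.1]{Ch} conjectured that $\mathcal{M}(z,T)\ll T^{2+\epsilon}$ for every $z$. Assing and Humphries \cite[Theorem~1.2]{AH} proved this for Heegner points of fundamental discriminant, using Waldspurger's formula and the spectral large sieve.

Our first result replaces $T^\epsilon$ by the optimal factor, at all points and all levels. We call $z\in\Hb$ a \emph{CM point} if it is quadratic over $\Q$. Every Heegner point is a CM point.

\begin{theorem}\label{th:sharp}
Let $q\in\mathbb{N}$ and let $\Omega\subset\Hb$ be compact. For $z\in\Omega$ and $T\ge2$, we have that
\[
\mathcal{M}(z,T)\ll_{q,\Omega}T^2(\log T)^2.
\]
For fixed $z$ and $T\to\infty$, the moment is $\asymp_{q,z} T^2(\log T)^2$ if $z$ is a CM point, and it is $o(T^2(\log T)^2)$ otherwise.
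\end{theorem}

\begin{rem}
The last assertion cannot be improved either. Let $\omega(T)>0$ tend to zero. The set of $z$ such that $\mathcal{M}(z,T)>n\,\omega(T)T^2\log^2T$ for some $T>n$ is open and contains all CM points. By Baire's theorem, uncountably many $z$ lie in this set for every $n$.
\end{rem}

At CM points we can evaluate the moment. In the presence of oldforms it depends on the basis, so we use an invariant version. For a cuspidal automorphic representation $\pi$ of conductor dividing $q$, let $\mathcal{B}_\pi(q)$ be the set of $\varphi\in\mathcal{B}(q)$ that generate $\pi$, and put
\[
V_\pi(z)=\sum_{\varphi\in\mathcal{B}_\pi(q)}|\varphi(z)|^2 .
\]
Then $V_\pi(z)^2\asymp_q\sum_{\varphi\in\mathcal{B}_\pi(q)}|\varphi(z)|^4$, with equality if $q=1$.

\begin{theorem}\label{th:asymp}
Let $q\in\mathbb{N}$ and let $z$ be a CM point. There is a quadratic polynomial $P=P_{q,z}$ with positive leading coefficient, and for each $\epsilon>0$ there is $\delta>0$, such that
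\begin{equation}\label{eq:asymp}
\sum_{t_\pi\in I}V_\pi(z)^2=\int_I tP(\log t)\,dt+O_{q,z,\epsilon}(|I|\,T^{1-\delta})
\end{equation}
for every interval $I\subseteq[T,2T]$ of length $|I|\ge T^{1/3+\epsilon}$. Moreover, given $G\ge T^\epsilon$, formula \eqref{eq:asymp} holds for all intervals $(s,s+G]\subseteq[T,2T]$ with $s$ outside a set of measure $O_{q,z,\epsilon}(T^{1-\delta})$.
\end{theorem}

\begin{rem}
Both proofs express the fourth moment through the norm of a theta kernel, as in the work of Khayutin, Nelson, and Steiner \cite{KS,KNS}. From these papers we also take the splitting of a matrix into its trace and its traceless part. In the spectral aspect, Steiner \cite[Theorem~3]{St} arrived at a conjectural count in which two matrices are coupled by an archimedean condition. We avoid this condition by continuing the kernel analytically, in the spirit of Bernstein and Reznikov \cite{BR}. The main work is then to obtain the right power of $\log T$ and to remove a weight $L(1,\pi,\ad)$ without loss. For this we isolate the matrices lying in one imaginary quadratic field, much as quasi-null subspaces are isolated in \cite{EMM}.
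\end{rem}

\begin{rem}
The exponent $\frac13$ is the familiar threshold for moments of $L$-functions and triple products \cite{Ju1,Iv,LLY,BJN,ABK,Wang}. The upper bound $|I|T^{1+\epsilon}$ at Heegner points has the same strength as those results. The new feature of Theorem~\ref{th:asymp} is the asymptotic formula, with no weights. Waldspurger's formula does not determine the moment in general, since it forgets the phases of the class group periods. We use instead the crossing equation of \cite{KMP,ABK}, which we extend to non-cuspidal forms of weight one.

We do not prove \eqref{eq:asymp} in \emph{every} window of length $T^{1/3-\delta}$, which would break the Weyl barrier. Nor do we treat short windows at points that are not CM.
\end{rem}

\subsection{Application to non-vanishing}

\begin{cor}
For every $z\in\Hb$ and all large $T$, there are $\gg_z T^2/(\log T)^2$ forms $\varphi\in\mathcal{B}(1)$ with $T\le t_\varphi\le2T$ and $|\varphi(z)|\ge\frac12$.
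\end{cor}

\begin{proof}
By the local Weyl law and the bound $E(z,\frac12+it)\ll t^{3/8+\epsilon}$ of \cite{Yo}, the mean of $|\varphi(z)|^2$ over this family is at least $1+o(1)$. The forms in question therefore contribute $\gg T^2$ to the second moment. Now apply the Cauchy--Schwarz inequality and Theorem~\ref{th:sharp}.
\end{proof}

\section{Preliminaries}

We may assume that $T$ is large. Unless we say otherwise, implied constants depend on $q$, $\epsilon$, and $\Omega$ (or on $z$, when $z$ is fixed). Finite volume quotients carry probability measures. We write $\tau(n)$ for the number of positive divisors of $n\neq0$, and $u(z,w)=|z-w|^2/(4\Im z\Im w)$.

\subsection{Adjoint \texorpdfstring{$L$}{L}-functions}

Let $L_\pi=L^q(1,\pi,\ad)$, where the Euler factors at $p\mid q$ are omitted. For $t_\pi\asymp T$ and $z\in\Omega$, it is known that
\begin{equation}\label{eq:known}
L_\pi^{\pm1}\ll T^\epsilon,\qquad V_\pi(z)\ll T^{5/6+\epsilon};
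\end{equation}
see \cite{HL,Li} and \cite{IS,Sa} respectively. We freely use the exponent $\frac7{64}$ towards the Ramanujan conjecture at all places \cite[Appendix~2]{Kim}. For $p\nmid q$, we have $\lambda_\pi(p^2)\ge-1$ and
\begin{equation}\label{eq:euler}
L_p(s,\pi,\ad)^{-1}=1-p^{-3s}-\lambda_\pi(p^2)(p^{-s}-p^{-2s}).
\end{equation}
Fix a smooth $W\colon[0,\infty)\to[0,1]$ that is supported in $[0,1]$ and equals $1$ on $[0,\frac12]$. Write $L^q(s,\pi,\ad)^{\pm1}=\sum b_\pi^\pm(n)n^{-s}$. For real characters $\chi$ modulo $q$, put
\[
M_X^\pm(\pi)=\sum_n\frac{b_\pi^\pm(n)}{n}W\Big(\frac nX\Big),\qquad
A_{X,\chi}(\pi)=\frac1X\sum_p\chi(p)\lambda_\pi(p^2)W\Big(\frac pX\Big)\log p .
\]
Removing $L_\pi$ by means of such short polynomials is a standard idea; compare \cite{KM}.

\begin{lemma}\label{lm:good}
Let $\kappa>0$. There is $\alpha>0$ such that all but $O(T^\kappa)$ of the $\pi$ with $T\le t_\pi\le2T$, which we call \emph{good}, have the following properties. First,
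\begin{equation}\label{eq:major}
L_\pi^{-1}\ll\prod_{p\le(\log T)^{1/25},\ p\nmid q}L_p(1,\pi,\ad)^{-1}.
\end{equation}
Second, if $\pi$ is not dihedral and $2\le X\le T$, then
\begin{equation}\label{eq:approx}
M_X^\pm(\pi)=L_\pi^{\pm1}+O(X^{-\alpha}T^\epsilon),\qquad A_{X,\chi}(\pi)\ll X^{-\alpha}T^\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{HT}, the $L$-functions of the cuspidal representations of $\mathrm{GL}_n$, $n\le3$, with analytic conductor $T^{O(1)}$ have altogether $O(T^{O(1-\sigma)+\epsilon})$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le5T$. If $\pi$ is not dihedral, we apply this to the cuspidal representations $\ad\,\pi\otimes\chi$ \cite{GJ}. Otherwise $\ad\,\pi=\chi\boxplus\pi'$, with $\chi$ quadratic of conductor dividing $q$ and $\pi'$ cuspidal, and we apply it to $\pi'$. Each of these representations arises from $O(1)$ choices of $\pi$ \cite[Theorem~4.1.2]{Ra}. Hence, if $\alpha$ is small, then for all but $O(T^\kappa)$ of the $\pi$ there is no such zero with $\Re s\ge1-2\alpha$.

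The Borel--Carath\'eodory and three circles theorems then show that the logarithms of these $L$-functions, and their derivatives, are $o(\log T)$ for $\Re s\ge1-\alpha$ and $|\Im s|\le T$. Mellin inversion and a contour shift give \eqref{eq:approx}. With $Z=(\log T)^{1/\alpha}$, they also give
\[
\log L_\pi=\sum_{p\nmid q}\frac{\lambda_\pi(p^2)}{p}W\Big(\frac pZ\Big)+O(1).
\]
Here higher prime powers contribute $O(1)$, as does $L(s,\chi)$ in the dihedral case. Since $\lambda_\pi(p^2)\ge-1$, the primes $p>(\log T)^{1/25}$ contribute at least $-O(1)$. As $\log L_p(1,\pi,\ad)=\lambda_\pi(p^2)/p+O(p^{-3/2})$, this proves \eqref{eq:major}.
\end{proof}

\subsection{Spherical functions}\label{sec:sph}

On the slit plane $\mathbb{C}\setminus(-\infty,0]$, let
\[
\Phi_t(\xi)={}_2F_1(\tfrac12+it,\tfrac12-it;1;1-\xi)=P_{-1/2+it}(2\xi-1),
\]
where $t\in[0,\infty)\cup i(0,\frac7{64}]$. For $\xi\ge1$, this is the eigenvalue of the operator that averages over circles $u=\xi-1$. In particular, $|\Phi_t(\xi)|\le1$ there. We have $\mathcal{D}\Phi_t=-(\frac14+t^2)\Phi_t$, where $\mathcal{D}=\partial_\xi\,\xi(\xi-1)\partial_\xi$ is the radial part of $-\Delta$. The Taylor coefficients of $\Phi_t$ in powers of $1-\xi$ are nonnegative, and $\Phi_t(\xi)/\cosh\pi t$ decays exponentially in $t$, locally uniformly on the slit plane.

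For $0<\zeta<\pi$, the Mehler--Dirichlet formula and its Abel inverse read
\begin{align}
\Phi_t(\sin^2\tfrac\zeta2)&=\frac2\pi\int_\zeta^\pi\frac{\cosh t(\pi-\phi)}{\sqrt{2(\cos\zeta-\cos\phi)}}\,d\phi,\notag\\
\frac{\sinh t(\pi-\zeta)}t&=\int_\zeta^\pi\frac{\Phi_t(\sin^2\frac\phi2)\sin\phi}{\sqrt{2(\cos\zeta-\cos\phi)}}\,d\phi.\label{eq:abel}
\end{align}
Restricting the first integral to $\phi\le2\zeta$ shows that
\begin{equation}\label{eq:lower}
\Phi_t(\xi)\gg\cosh\pi t\qquad\text{if }0<\xi\le\tfrac14\text{ and }|t|^2\xi\ll1.
\end{equation}
For $\xi=\sin^2\frac\phi2$ and $\beta=\tan\frac\phi4$, with $\Re\phi>0$ and $|\phi|\le1$, we have the classical expansion
\begin{equation}\label{eq:HC}
\Phi_t(1/\xi)=\sum_\pm\frac{\Gamma(\pm it)}{\sqrt\pi\,\Gamma(\frac12\pm it)}\,\beta^{1\mp2it}\,{}_2F_1(\tfrac12,\tfrac12\mp it;1\mp it;\beta^4).
\end{equation}
For real $t$, the coefficients of these hypergeometric series have modulus at most $1$. For $|t|\le1$, the maximum principle on the rectangle $|\Re t|\le1$, $|\Im t|\le\frac18$ gives $\Phi_t(1/\xi)\ll|\phi|^{3/4}$.

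Given $w_1,\dots,w_4\in\Hb$, put
\begin{equation}\label{eq:cross}
w_{jk}=\frac{w_j-\overline{w_k}}{2i},\qquad \xi(\mathbf{w})=\frac{w_{13}w_{42}}{w_{12}w_{43}}.
\end{equation}
On the \emph{real slice} $w_1=w_2$, $w_3=w_4$, we have $\xi(\mathbf{w})=1+u(w_1,w_3)$. A function that is holomorphic in $(w_1,\overline{w_2},\overline{w_3},w_4)$ near $(i,i,i,i)$ is determined by its values on this slice.

\subsection{The theta kernel}

Choose $g_z\in\SL_2(\R)$ with $g_zi=z$. For $\gamma\in\Mat_2(\R)$ with $g_z^{-1}\gamma g_z=\begin{psmallmatrix}x_1&x_2\\x_3&x_4\end{psmallmatrix}$, put
\[
Q_\pm(\gamma)=\tfrac14\big((x_1\pm x_4)^2+(x_2\mp x_3)^2\big).
\]
Then $Q_+-Q_-=\det$, and $Q_++Q_-$ is positive definite, uniformly for $z\in\Omega$. Let $R$ be the set of integral matrices with lower left entry divisible by $q$ and determinant coprime to $q$. Define
\[
\mathcal{F}(w_1,w_2)=w_{12}\sum_{\gamma\in R}e\big(Q_+(\gamma)w_1-Q_-(\gamma)\overline{w_2}\big),\qquad\Theta(w)=\mathcal{F}(w,w).
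\]
The transformation law for Siegel theta series, continued from the diagonal, states that for $\sigma\in\SL_2(\Z)$,
\begin{equation}\label{eq:cusp}
\mathcal{F}(\sigma w_1,\sigma w_2)=w_{12}\sum_{\gamma\in q^{-1}\Mat_2(\Z)}c_\sigma(\gamma)\,e\big(Q_+(\gamma)w_1-Q_-(\gamma)\overline{w_2}\big).
\end{equation}
The coefficients come from the finite Weil representation. They are periodic modulo $q\Mat_2(\Z)$, they depend only on $\Gamma_0(q^2)\sigma$, and they are multiplied by $e(\det\gamma)$ when $\sigma$ is replaced by $\sigma\begin{psmallmatrix}1&1\\0&1\end{psmallmatrix}$. In particular, $\Theta$ is $\Gamma_0(q^2)$-invariant. Since $\Delta y=0$, the function $\Delta\Theta$ decays exponentially at every cusp.

Let $\Theta_\pi$ be the projection of $\Theta$ onto the cusp forms of level $q^2$ that belong to $\pi$. The next lemma is a variant, for arbitrary level, of the identity used in \cite{KNS}.

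\begin{lemma}\label{lm:theta}
We have $\Theta_\pi=0$ unless the conductor of $\pi$ divides $q$. In that case
\[
\cosh(\pi t_\pi)\|\Theta_\pi\|^2=c_qL_\pi V_\pi(z)^2
\]
for a constant $c_q>0$.
\end{lemma}

\begin{proof}
Let $n\ne0$ be coprime to $q$. If $\det\gamma=n$, then $Q_++Q_-=|n|(1+2u)$, where $u=u(\gamma z,z)$ for $n>0$ and $u=u(\gamma\bar z,z)$ for $n<0$. The Selberg transform of $e^{-2\pi|n|y(1+2u)}$ is $2(|n|y)^{-1/2}K_{it}(2\pi|n|y)$. By the pretrace formula \cite[Theorem~7.4]{Iw}, the $n$-th Fourier coefficient of $\Delta\Theta$ is therefore
\[
c\sum_\pi(\tfrac14+t_\pi^2)V_\pi(z)\lambda_\pi(n)\sqrt y\,K_{it_\pi}(2\pi|n|y)
\]
plus an integral over the continuous spectrum. Here $c=c(q)>0$, and $\lambda_\pi(-1)$ is the parity of $\pi$. The other nonconstant coefficients vanish.

The spectral expansion of $\Delta\Theta$ gives a second expression for each coefficient as an integral of $\sqrt y\,K_{it}(2\pi|n|y)$ against a measure in $t$. The two measures agree. Indeed, both become finite after division by $\cosh\frac{\pi t}2$, and
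\[
\int_0^\infty K_{it}(v)\cos(v\sinh r)\,dv=\frac{\pi\cos tr}{2\cosh\frac{\pi t}2}.
\]
We compare their atoms and separate the representations with equal $t_\pi$. This gives
\[
\Theta_\pi=cV_\pi(z)\sum_{n\neq0,\ (n,q)=1}\lambda_\pi(n)\sqrt y\,K_{it_\pi}(2\pi|n|y)e(nx),
\]
because the series on the right is a cusp form of level $q^2$ belonging to $\pi$. The Rankin--Selberg method evaluates its norm.
\end{proof}

\section{Proof of Theorem~\ref{th:sharp}}

The lower bound at CM points follows from Theorem~\ref{th:asymp}. For the upper bounds, we need two counting results. Let $\mathcal{S}(A,B)$ be the set of nonzero $\gamma\in\Mat_2(\Z)$ with $Q_+(\gamma)/A^2+Q_-(\gamma)/B^2\le1$. Let $\mathcal{N}(A,B)$ be the number of pairs of elements of $\mathcal{S}(A,B)$ with equal determinant.

\begin{prop}\label{pr:count}
For $z\in\Omega$ and $A,B>0$, we have that
\begin{equation}\label{eq:count1}
\mathcal{N}(A,B)\ll(1+B)^8(A^2+B^2)\log^{25/13}(2+A).
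\end{equation}
There is $c_0=c_0(\Omega)>0$ such that, for $B\le c_0$, each non-scalar element of $\mathcal{S}(A,B)$ generates an imaginary quadratic field. If in addition $\mathcal{S}(A,B)$ contains two elements that do not commute, then
\begin{equation}\label{eq:count2}
\mathcal{N}(A,B)\ll A^2B\log^3(2+A).
\end{equation}
\end{prop}

\begin{prop}\label{pr:binary}
Let $r_D(n)=\sharp\{(m,j)\in\Z^2:m^2+Dj^2=n\}$. For $D\in\mathbb{N}$, squarefree $d$, and $X\ge2$, we have that
\[
\sum_{1\le n\le X,\ d\mid n}r_D(n)^2\ll d^{-1/4}X(1+D^{-1/4}\log X).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Put $\mathcal{L}=\log T$ and $Y=\exp(\mathcal{L}^{1/20})$.

\emph{Step 1: the test function.} The function $\Delta\Theta$ is the restriction to the diagonal of
\[
\widetilde{\mathcal{F}}=-4w_{12}^2\,\partial_{w_1}\partial_{\overline{w_2}}\mathcal{F}
=4\pi w_{12}^2\sum_{\gamma\in R}(Q_++Q_--4\pi w_{12}Q_+Q_-)\,e(Q_+w_1-Q_-\overline{w_2}).
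\]
The function $g\mapsto\widetilde{\mathcal{F}}(gw_1,gw_2)$ lies in $L^2(\Gamma_0(q^2)\backslash\SL_2(\R))$ and depends holomorphically on $(w_1,\overline{w_2})$. Let $\widetilde{\mathcal{F}}_\pi(w_1,w_2)$ be its $\pi$-isotypic component. The identity
\[
\langle\widetilde{\mathcal{F}}_\pi(w_1,w_2),\widetilde{\mathcal{F}}_\pi(w_3,w_4)\rangle=(\tfrac14+t_\pi^2)^2\|\Theta_\pi\|^2\,\Phi_{t_\pi}(\xi(\mathbf{w}))
\]
holds on the real slice, and hence near $(i,i,i,i)$. By analyticity it holds along the whole curve $\mathbf{w}=(iv,i,iv,i)$, $v>0$, on which $\xi=4v/(1+v)^2$. We take $v=T^{-2}$ and set
\[
\Psi(g)=T^{-3}\widetilde{\mathcal{F}}(g\cdot iT^{-2},gi).
\]
By \eqref{eq:lower} and Lemma~\ref{lm:theta}, we have $V_\pi(z)^2\ll T^2L_\pi^{-1}\|\Psi_\pi\|^2$ for $T\le t_\pi\le2T$.

Let $M$ be the Hecke operator obtained from the product in \eqref{eq:major} on replacing $\lambda_\pi(p^2)$ by $T_{p^2}$ in \eqref{eq:euler}. Since $-1\le T_{p^2}\le p+1+p^{-1}$, its factor at $p$ lies between $0$ and $1+p^{-1}$. Thus $0\le M\ll\log\mathcal{L}$. Moreover, $M=\sum m(\ell)T_{\ell^2}$ with $\ell$ squarefree, $\ell^2\le Y$, and $m(\ell)\ll\tau(\ell)/\ell$. Lemma~\ref{lm:good} with $\kappa=\frac14$, and \eqref{eq:known} for the remaining $\pi$, now give
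\begin{equation}\label{eq:bessel}
\mathcal{M}(z,T)\ll T^2\langle M\Psi,\Psi\rangle+T^2 .
\end{equation}

\emph{Step 2: reduction to one quadratic field.} Write $g=\sigma n(x)a(y)k$, with $\sigma\in\SL_2(\Z)$ and Iwasawa coordinates satisfying $y\ge\frac12$. Put $\eta=\Im(k\cdot iT^{-2})$. Then $T^{-2}\le\eta\le T^2$, and $\int\eta\,dk=1$ by the mean value property of harmonic functions. The two points at which \eqref{eq:cusp} is evaluated have imaginary parts $y\eta$ and $y$, and $|w_{12}|\asymp Ty\eta^{1/2}$. After rescaling $\gamma$ by $q$, we obtain
\[
\Psi(g)=\sum_{0\ne\gamma\in\Mat_2(\Z)}\Psi_\gamma^\sigma(y,k)\,e\Big(\frac{x\det\gamma}{q^2}\Big),
\]
where, with $\|\gamma\|_\eta^2=\eta Q_+(\gamma)+Q_-(\gamma)$ and some $c>0$,
\begin{equation}\label{eq:term}
\Psi_\gamma^\sigma(y,k)\ll y(T^{-1}+\eta T^{-1}+\eta^{1/2})e^{-cy\|\gamma\|_\eta^2}\ll y\eta^{1/2}e^{-cy\|\gamma\|_\eta^2}.
\end{equation}

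Let $\gamma_\eta$ be a non-scalar integral matrix with $\|\gamma_\eta\|_\eta$ minimal, ties being broken by a fixed ordering. Put $\mathcal{K}_\eta=\Q[\gamma_\eta]$ if $\|\gamma_\eta\|_\eta\le c_0$, and $\mathcal{K}_\eta=\Q$ otherwise. In the cuspidal regions $y>Y$, let $\Psi^\flat$ be the sum of the terms with $\gamma\in\mathcal{K}_\eta$. Elsewhere, let $\Psi^\flat=0$. The properties of $c_\sigma$ make this a well defined function on $\Gamma_0(q^2)\backslash\SL_2(\R)$.

By \eqref{eq:term} and Parseval's identity,
\[
\int_0^{q^2}|\Psi|^2dx\ll y^2\eta\sum_{j\ge1}e^{-cj}\,\mathcal{N}\Big(\sqrt{\frac j{y\eta}},\sqrt{\frac jy}\Big)\ll y(1+\eta)\mathcal{L}^{25/13}.
\]
For $\Psi-\Psi^\flat$ and $y>Y$, we need only those $j$ for which the set $\mathcal{S}(A,B)$ has an element outside $\mathcal{K}_\eta$. If $B\le c_0$, then $\gamma_\eta$ lies in this set and does not commute with that element, so \eqref{eq:count2} applies. If $B>c_0$, we may insert a factor $B$ in \eqref{eq:count1}. Hence $\int_0^{q^2}|\Psi-\Psi^\flat|^2dx\ll y^{1/2}(1+\eta)\mathcal{L}^3$ for $y>Y$. Integration against $y^{-2}dy\,dk$ yields
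\begin{equation}\label{eq:rest}
\|\Psi-\Psi^\flat\|^2\ll\mathcal{L}^{25/13}\log Y+\mathcal{L}^3Y^{-1/2}\ll\mathcal{L}^{2-1/40}.
\end{equation}

\emph{Step 3: the contribution of the field.} Let $e_\eta$ be a primitive traceless integral matrix in $\mathcal{K}_\eta$, and put $D_\eta=\det e_\eta\ge1$. If $\mathcal{K}_\eta=\Q$, put $D_\eta=1$. An integral $\gamma\in\mathcal{K}_\eta$ has the form $\frac12(m+je_\eta)$, so that $4\det\gamma=m^2+D_\eta j^2$. Also $\|\gamma\|_\eta^2\ge\eta\det\gamma$. For $y>1$, the coefficient $c_n^\sigma(y,k)$ of $e(nx/q^2)$ in $\Psi^\flat$ therefore vanishes for $n\le0$, and otherwise
\[
c_n^\sigma(y,k)\ll y\eta^{1/2}r_{D_\eta}(4n)e^{-cy\eta n}.
\]
Put $\mathcal{E}=\mathcal{L}+\mathcal{L}^2\int D_\eta^{-1/4}dk$. By Proposition~\ref{pr:binary},
\[
S_d\coloneqq\max_\sigma\sum_{d\mid n}\iint_{y>1}|c_n^\sigma|^2\,\frac{dy\,dk}{y^2}
\ll\int\sum_{d\mid n}\frac{r_{D_\eta}(4n)^2}{n}e^{-cn/T^2}dk\ll\operatorname{rad}(d)^{-1/4}\mathcal{E}.
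\]

Let $\ell$ be squarefree and coprime to $q$, with $\ell^2\le Y$. At the cusp $\sigma\infty$, the operator $T_{\ell^2}$ is represented by the matrices $\sigma_a\begin{psmallmatrix}a&bq^2\\0&d\end{psmallmatrix}$ with $ad=\ell^2$ and $b$ modulo $d$, where $\sigma_a\in\SL_2(\Z)$ does not depend on $b$. For $y>Y$ we have $ay/d>1$, and so
\[
T_{\ell^2}\Psi^\flat(g)=\sum_{ad=\ell^2}\sqrt{\frac da}\,\sum_{n\ge1}c_{dn}^{\sigma_a}\Big(\frac{ay}d,k\Big)e\Big(\frac{anx}{q^2}\Big).
\]
As $\Psi^\flat$ is supported on $y>Y$, the Cauchy--Schwarz inequality gives
\[
\langle T_{\ell^2}\Psi^\flat,\Psi^\flat\rangle\ll\sum_{ad=\ell^2}(S_aS_d)^{1/2}\ll\tau(\ell^2)\ell^{-1/8}\mathcal{E}.
\]
Summing against $m(\ell)$, we find that $\langle M\Psi^\flat,\Psi^\flat\rangle\ll\mathcal{E}$. Together with \eqref{eq:bessel}, \eqref{eq:rest}, and $0\le M\ll\log\mathcal{L}$, this shows that
\[
\mathcal{M}(z,T)\ll T^2\mathcal{L}^2\Big(\int D_\eta^{-1/4}dk+\mathcal{L}^{-1/50}\Big).
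\]
The uniform bound follows.

Finally, fix a point $z$ that is not CM. By Minkowski's theorem, $\|\gamma_\eta\|_\eta\to0$ as $\eta\to0$, and so $Q_-(e_\eta)\to0$. If $D_\eta$ stayed bounded along a sequence, then $e_\eta$ would take finitely many values along it. One of these would satisfy $Q_-(e_\eta)=0$ and so would fix $z$, which is impossible. Hence $D_\eta\to\infty$. Since $\eta\to0$ for almost every $k$ as $T\to\infty$, the last integral tends to zero.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:count}}

Let $\Lambda$ be the lattice of traceless integral matrices, with the form $\langle u,v\rangle=-\operatorname{tr}(uv)$. This form has signature $(1,2)$ and determinant $2$, and $\langle u,u\rangle=2\det u$. On $\Lambda\otimes\R$, the forms $Q_+$ and $Q_-$ have ranks $1$ and $2$. Choose $c_0$ so small that $\det u>0$ for all nonzero $u\in\Lambda$ with $Q_-(u)\le(8c_0)^2$. For $A\ge2$, put
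\[
\|u\|^2=\frac{Q_+(u)}{A^2}+\frac{Q_-(u)}{(4c_0)^2},\qquad\mathcal{T}=\{u\in\Lambda:\|u\|\le1\}.
\]
There are $O(A)$ lattice points with $\|u\|\le2$. The nonzero ones have positive determinant, so no two of them are orthogonal.

\begin{lemma}\label{lm:tube}
We have $\sum_{u,v\in\mathcal{T}\setminus\{0\}}\tau(\langle u,v\rangle)^2\ll A^2\log^6A$. The equation
\begin{equation}\label{eq:orth}
2mm'+\langle u,v\rangle=0
\end{equation}
has $O(A^2\log^{25/13}A)$ solutions with $u,v\in\mathcal{T}$ and integers $|m|,|m'|\le A$.
\end{lemma}

\begin{proof}
We may assume that $A$ is large. The solutions with $u=0$ or $v=0$ number $O(A^2)$, and we discard them. Let $e$ be a shortest nonzero vector of $\Lambda$, and put
\[
K=\|e\|^{-1},\qquad J=A/K,\qquad E=\langle e,e\rangle .
\]
Then $A^{1/3}\ll K\ll A$ and $1\le E\ll J^2$. The set $\mathcal{T}$ meets $O(J)$ cosets $\bar u\in\Lambda/\Z e$. In the quotient norm, $\Lambda/\Z e$ has covolume $\asymp1/J$. Let $\bar u_0$ be a shortest nonzero vector in it. Every vector independent of $\bar u_0$ has norm $\gg J^{-1/2}$.

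The bilinear form
\[
h(\bar u,\bar v)=\langle u,e\rangle\langle v,e\rangle-E\langle u,v\rangle
\]
is well defined and positive definite on $\Lambda/\Z e$. The Euclidean length of $u\wedge e$ is $O(A\|e\|\|\bar u\|)$, so $h(\bar u,\bar u)\ll J^2\|\bar u\|^2$. Put $g(\bar u)=\gcd(E,\langle u,e\rangle)$, which divides $h(\bar u,\bar u)$. We claim that
\begin{equation}\label{eq:gcd}
\sum_{0<\|\bar u\|\le1}\tau(g(\bar u))^3\ll J(\log\log A)^8 .
\end{equation}
We bound $\tau(g)^3$ by $\sum_{d\mid g}\tau(d)^3$. For $d\mid E$, the condition $d\mid g(\bar u)$ defines a sublattice of index at least $d/2$. If its points in the unit disc span the plane, there are $O(J/d)$ of them. If they are multiples of a primitive vector other than $\pm\bar u_0$, there are $O(J^{1/2})$ of them. Both cases contribute acceptably after summing over $d\mid E$. In the remaining case, there are $O((d,g(\bar u_0))/(d\|\bar u_0\|))$ nonzero points. These contribute
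\[
\ll\tau(g(\bar u_0))^4\|\bar u_0\|^{-1}(\log\log A)^8.
\]
Since $\tau(g(\bar u_0))^4\ll g(\bar u_0)^{1/2}\ll J\|\bar u_0\|$, the claim follows.

Let $k\in\{1,2\}$. For integers $a\ne0$ and $b$ of size $A^{O(1)}$, Shiu's theorem \cite{Sh} gives
\begin{equation}\label{eq:shiu}
\sum_{|j|\le2K,\ aj+b\ne0}\tau(aj+b)^k\ll K\,\tau(\gcd(a,b))^k(\log A)^{2^k-1}.
\end{equation}
We split the sum of $\tau(\langle u,v\rangle)^k$ according to the pair of cosets $(\bar u,\bar v)$.

Suppose first that $h=h(\bar u,\bar v)\ne0$. For fixed $u$, we sum over $v$ using \eqref{eq:shiu}. The greatest common divisor that appears divides both $\langle u,e\rangle$ and $h$. For $d\mid h$, the number of $u\in\mathcal{T}$ in the coset with $d\mid\langle u,e\rangle$ is $O(1+K(d,g(\bar u))/d)$. The pair of cosets therefore contributes
\[
\ll K^2\tau(g(\bar u))^3(\log A)^{2^k-1}(\log\log A)^4 .
\]
By \eqref{eq:gcd}, all such pairs contribute $O(A^2(\log A)^{2^k-1}(\log\log A)^{12})$. This is acceptable for both assertions.

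Now consider pairs with $h=0$. There are $O(J^{3/2})$ of these. Indeed, if both cosets are nonzero, then each determines the direction of the other, and at least one is independent of $\bar u_0$. On such a pair we have $E\langle u,v\rangle=\langle u,e\rangle\langle v,e\rangle$. By \eqref{eq:shiu}, their total contribution is
\[
\ll J^{3/2}K^2\tau(E)^{2k}(\log A)^{2^{k+1}-2}\ll A^2J^{-1/3}(\log A)^{2^{k+1}-2}.
\]
With $k=2$, this proves the first assertion.

For the second we need another bound when $J$ is small. If $h=0$, then \eqref{eq:orth} becomes $(-2Em)m'=\langle u,e\rangle\langle v,e\rangle$. The four factors are nonzero and $O(AJ^2)$, and $u\mapsto\langle u,e\rangle$ is injective on $\mathcal{T}$. The standard count for $x_1x_2=x_3x_4$ gives $O(A^2J^4\log A)$ solutions. It remains to note that
\[
\min(J^4\log A,\ J^{-1/3}\log^2A)\le\log^{25/13}A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:count}]
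We may assume that $\mathcal{S}(A,B)$ is nonempty, so that $A+B\gg1$. Write $2\gamma_i=m_i+x_i$ with $m_i\in\Z$ and $x_i\in\Lambda$. The equation $\det\gamma_1=\det\gamma_2$ is \eqref{eq:orth}, with
\[
m=m_1-m_2,\quad m'=m_1+m_2,\quad u=x_1-x_2,\quad v=x_1+x_2.
\]
The vectors $(m,u)$ and $(m',v)$ lie in the dilate, by a factor $O(1+B)$, of the convex body in Lemma~\ref{lm:tube} with parameter $2+A$. When one of them is fixed, the other runs over a lattice. Dilating a symmetric convex body in $\R^4$ by $\lambda\ge1$ multiplies the number of points of any lattice in it by $O(\lambda^4)$. Applying this to each vector in turn gives \eqref{eq:count1}.

Let $B\le c_0$. A nonzero $x_i$ has $\det x_i>0$, so it generates an imaginary quadratic field. The vectors $u,v$ lie in an ellipsoid with semi-axes $\asymp A,B,B$, which is contained in $\mathcal{T}$ for the parameter $2+4A$. If $\mathcal{S}(A,B)$ contains non-commuting elements, then the lattice points in this ellipsoid span at least a plane. Comparing with the area of the section, or with the volume, shows that there are $O(AB)$ of them. Thus there are $O(A^2B)$ solutions with $u=0$ or $v=0$. By the Cauchy--Schwarz inequality and Lemma~\ref{lm:tube}, the others number
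\[
\ll\sum_{u,v}\tau(\langle u,v\rangle)\ll AB\cdot A\log^3(2+A).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pr:binary}}

Let $Q$ be a positive definite integral binary form. Its zeros modulo the squarefree number $d$ form a union of at most $\tau(d)$ lattices, on each of which $Q/d$ is integral. Hence
\begin{equation}\label{eq:bin}
\sharp\{v\ne0:Q(v)\le Z,\ d\mid Q(v)\}\ll\tau(d)Z/d .
\end{equation}
This handles the solutions of $m_1^2+Dj_1^2=m_2^2+Dj_2^2=n$ with $m_1=\pm m_2$. For the others, there are a factorisation $D=D_1D_2$ and nonzero integers $r,r',s,s'$ such that
\[
m_1-m_2=D_1rs,\quad m_1+m_2=D_2r's',\quad j_2-j_1=rs',\quad j_2+j_1=r's .
\]
Then $4n=Q(r,r')Q(s,s')$ for $Q(r,r')=D_1r^2+D_2r'^2$. We can write $d=d_1d_2$, where $d_1$ divides the first factor and $d_2$ the second. The number of $(r,r')$ with $rr'\ne0$, $Q(r,r')\le Z$, and $d_1\mid Q(r,r')$ is
\[
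\ll Z\min(D^{-1/2},\tau(d_1)/d_1)\ll ZD^{-1/4}d_1^{-1/3},
\]
and likewise for $(s,s')$. A dyadic decomposition bounds the number of these solutions by $O(\tau(D)\tau(d)D^{-1/2}d^{-1/3}X\log X)$, which suffices. \qed

\section{Proof of Theorem~\ref{th:asymp}}

At a CM point, the theta kernel is built from holomorphic forms of weight one. We first state a result about such forms that is uniform in their level.

For $N\ge3$, let $\mathcal{U}_N$ be the set of $f\in M_1(\Gamma(N))$ with $|(f|\sigma)(w)|\le1$ for all $\sigma\in\SL_2(\Z)$ and $\Im w\ge\frac12$. Such a form satisfies $f|\sigma\ll1+y^{-1}$ everywhere, and $f|\sigma=(f|\sigma)(\infty)+O(e^{-2\pi y/N})$ for $y\ge\frac12$. For $\ff=(f_1,f_2,f_3,f_4)\in\mathcal{U}_N^4$, put
\[
F_1=yf_1\overline{f_2},\quad F_2=yf_3\overline{f_4},\quad a(\ff)=\langle\Delta F_1,1\rangle\overline{\langle\Delta F_2,1\rangle},\quad\ff^\vee=(f_1,f_3,f_2,f_4).
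\]
The functions $\Delta^kF_j$, $k\ge1$, decay exponentially at the cusps, and $\|\Delta F_j\|\ll N^{O(1)}$. The spectral theorem gives a complex measure $\mu_\ff$ on $[0,\infty)\cup i(0,\frac7{64}]$ such that
\begin{equation}\label{eq:mu}
\langle h(\Delta)\Delta F_1,\Delta F_2\rangle=h(0)a(\ff)+\int h(\tfrac14+t^2)(\tfrac14+t^2)^2\,\frac{d\mu_\ff(t)}{\cosh\pi t}
\end{equation}
for bounded $h$. This measure is sesquilinear in $(F_1,F_2)$ and positive if $F_1=F_2$. In general, $2|\mu_\ff|$ is at most the sum of the measures attached to $(F_1,F_1)$ and $(F_2,F_2)$. We write $A\prec B$ for $A\ll(N\log T)^{O(1)}B$, with absolute constants.

\begin{prop}\label{pr:weyl}
There is a polynomial $P_\ff$ of degree at most $2$, with coefficients $\ll N^{O(1)}$ and quadratic coefficient $4\pi a(\ff^\vee)$, such that $E(I)=\mu_\ff(I)-\int_ItP_\ff(\log t)\,dt$ satisfies
\[
E(I)\prec T^{4/3},\qquad\int_T^{2T-G}|E((s,s+G])|^2\,ds\prec T^3
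\]
for all intervals $I\subseteq[T,2T]$ and all $1\le G\le T^{1/2}$.
\end{prop}

Now let $z$ be a CM point. Define a positive measure $\mu$ by \eqref{eq:mu} with $F_1=F_2=\Theta$. By also diagonalising the Hecke operators, we view it as a measure on the representations $\pi$ of level $q^2$, cuspidal or Eisenstein. We write $\int_I$ for the integral over $t_\pi\in I$. By Lemma~\ref{lm:theta}, the atoms are $\mu(\{\pi\})=c_qL_\pi V_\pi(z)^2$. An Eisenstein representation is given by $t\ge0$ and a character $\psi$ modulo $q$, and it has $\lambda_\pi(p^2)=1+2\Re(\psi(p)^2p^{2it})$. We call $\pi$ \emph{thin} if it is Eisenstein or dihedral.

\begin{prop}\label{pr:thin}
There is $\delta_0>0$ such that the thin $\pi$ with $T\le t_\pi\le2T$ have $\mu$-measure $O(T^{2-\delta_0})$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:asymp}]
\emph{Step 1: twisted moments.} The plane $Q_-=0$ is spanned by the matrices fixing $z$. Since $z$ is CM, this plane and its orthogonal complement $Q_+=0$ are rational, and $R$ is a finite union of cosets of a lattice adapted to them. Therefore
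\[
\Theta=y\sum_jf_j\overline{g_j}
\]
for finitely many binary theta series $f_j,g_j\in M_1(\Gamma(N_0))$, with $N_0=N_0(q,z)$. For $ad=\ell$, the forms $f_j(\frac{aw+b}d)$ and $g_j(\frac{aw+b}d)$ are multiples of elements of $\mathcal{U}_{N_0\ell}$ by factors $\ll\ell^{O(1)}$. We apply Proposition~\ref{pr:weyl} to the terms of the pair $(T_\ell\Theta,\Theta)$. For $(\ell,q)=1$, this gives
\begin{equation}\label{eq:twist}
\int_I\lambda_\pi(\ell)\,d\mu=\int_ItP_\ell(\log t)\,dt+E_\ell(I),
\end{equation}
where $\deg P_\ell\le2$ and $E_\ell$ obeys the bounds of that proposition with $N=N_0\ell$. In particular, a unit interval has $\mu$-measure $O(T^{4/3}\log^{O(1)}T)$.

By Green's formula, $\langle\Delta(yf\bar g),1\rangle$ is $-3/\pi$ times the mean over $\sigma$ of $(f|\sigma)(\infty)\overline{(g|\sigma)(\infty)}$. So the quadratic coefficient of $P_1$ is a positive multiple of the mean over $\sigma,\sigma'$ of
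\[
\Big|\sum_j(f_j|\sigma)(\infty)\overline{(g_j|\sigma')(\infty)}\Big|^2 .
\]
For $\sigma=\sigma'=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$, the inner sum is $\lim_{y\to0}y\Theta(iy)$, which is positive because $R$ has positive density. Hence $P_1$ has positive quadratic coefficient.

\emph{Step 2: admissible intervals.} Assume that $\epsilon<\frac1{10}$, and apply Lemma~\ref{lm:good} with $\kappa=\epsilon/4$. Call an Eisenstein representation good if $L(s,\psi^2)$ has no zero with $\Re s\ge1-2\alpha$ and $|\Im s+2t|\le T^\kappa$. By the density estimate in the proof of that lemma, the spectral parameters of the $\pi$ that are not good lie in $O(T^{2\kappa})$ unit intervals.

Let $T^{\omega/3}\le X\le T^\omega$, where $\omega>0$ is small in terms of $\epsilon$ and $\delta_0$. Below, $\delta>0$ depends only on $\epsilon$ and may decrease from line to line. Call $I\subseteq[T,2T]$ \emph{admissible} if
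\[
\sum_{\ell\le X^4,\ (\ell,q)=1}|E_\ell(I)|+\mu(\{\pi\text{ not good}:t_\pi\in I\})\le|I|\,T^{1-\epsilon/4}.
\]
By Step~1, every interval of length at least $T^{1/3+\epsilon}$ is admissible. For $T^\epsilon\le G\le T^{1/2}$, the interval $(s,s+G]$ is admissible for $s$ outside a set of measure $O(T^{1-\delta})$. This follows from Chebyshev's inequality, once we discard the intervals that meet one of the $O(T^{2\kappa})$ unit intervals above. It suffices to prove \eqref{eq:asymp} for admissible $I$.

We shall use the following consequence of the equivalence of norms on polynomials in $\log(t/T)$.
\begin{itemize}
\item[$(*)$] Suppose that $\deg P\le2$ and $\int_ItP(\log t)\,dt\ll T^{2-\delta}$ for each third $I$ of $[T,2T]$. Then $P(\log t)\ll T^{-\delta}$ on $[T,2T]$, and the coefficients of $P$ are $O(T^{-\delta}\log^2T)$.
\end{itemize}

\emph{Step 3: the thin spectrum in short intervals.} Put $\mathcal{A}=\sum_\chi A_{X,\chi}^2\ge0$. Both $\mathcal{A}$ and $M_X^\pm$ are combinations of the $\lambda_\pi(\ell)$, $\ell\le X^4$, with coefficients $\ll X^{O(1)}$. For admissible $I$, we deduce from \eqref{eq:twist} that
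\begin{equation}\label{eq:amp}
\int_I\mathcal{A}\,d\mu=\int_ItP_{\mathcal{A}}(\log t)\,dt+O(|I|T^{1-\delta})
\end{equation}
with $\deg P_{\mathcal{A}}\le2$. By \eqref{eq:approx} and Proposition~\ref{pr:thin}, the integral of $\mathcal{A}$ over all of $[T,2T]$ is $O(T^{2-\delta})$. Thus $(*)$ applies to $P_{\mathcal{A}}$, and \eqref{eq:amp} is $O(|I|T^{1-\delta})$.

On the other hand, $\mathcal{A}\gg1$ on good thin representations. To see this, let $\chi_0$ be the principal character. For good Eisenstein $\pi$, the prime number theorem and the absence of zeros give $A_{X,\chi_0}=\int W+o(1)$. If $\pi$ is dihedral with respect to $\chi$, then $\lambda_\pi(p^2)=-1$ whenever $\chi(p)=-1$, so that $A_{X,\chi}-A_{X,\chi_0}=\int W+o(1)$. We conclude that the thin $\pi$ with $t_\pi\in I$ have measure $O(|I|T^{1-\delta})$.

\emph{Step 4: removal of the weight.} Thin representations are tempered, so $M_X^\pm\ll\log^3T$ on them. We combine Step~3 with \eqref{eq:known}, \eqref{eq:approx}, and \eqref{eq:twist}. For admissible $I$, this gives
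\begin{equation}\label{eq:final}
c_q\sum_{t_\pi\in I}L_\pi^{1\pm1}V_\pi(z)^2=\int_ItP_X^\pm(\log t)\,dt+O(|I|T^{1-\delta}),
\end{equation}
where $P_X^\pm$ has degree at most $2$ and does not depend on $T$. The left side does not depend on $X$. Comparing $X$ with $2X$ for $T=X^{2/\omega}$ and using $(*)$, we see that the coefficients of $P_{2X}^\pm-P_X^\pm$ are $O(X^{-\delta})$. Hence $P_X^\pm$ converges along powers of two to a polynomial $P^\pm$, with error $O(X^{-\delta})$, and \eqref{eq:final} holds with $P^\pm$ in place of $P_X^\pm$. The lower sign gives \eqref{eq:asymp} with $P=P^-/c_q$.

Finally, Steps~1 and~3 show that $\sum L_\pi V_\pi(z)^2\asymp T^2\log^2T$ over $[T,2T]$. The upper sign in \eqref{eq:final} shows that $\sum L_\pi^2V_\pi(z)^2\ll T^2\log^2T$. By the Cauchy--Schwarz inequality, $\sum V_\pi(z)^2\gg T^2\log^2T$. Thus $P$ has degree $2$ and positive leading coefficient.
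\end{proof}

\subsection{The crossing equation}

For $\ff\in\mathcal{U}_N^4$, put
\[
\mathcal{H}_\ff(\xi)=\int\Phi_t(\xi)\,\frac{d\mu_\ff(t)}{\cosh\pi t}.
\]
The next lemma is the analogue of the crossing equation in \cite{KMP,ABK}. Our forms need not be cuspidal, so we regularise as in \cite{Za}. This is the source of the logarithms.

\begin{lemma}\label{lm:crossing}
We have $|\mu_\ff|(\{|t|\le T\})\ll N^{O(1)}T^2\log^2T$ for $T\ge2$, so that $\mathcal{H}_\ff$ is holomorphic on the slit plane. For $|\xi|\le\frac12$ in the slit plane,
\begin{equation}\label{eq:crossing}
\xi\,\mathcal{H}_\ff(\xi)=p_\ff(\log\xi)+\mathcal{H}_{\ff^\vee}(1/\xi)+O(N^{O(1)}|\xi\log\xi|).
\end{equation}
Here $p_\ff$ has degree at most $2$, coefficients $\ll N^{O(1)}$, and quadratic coefficient $\frac12a(\ff^\vee)$.
\end{lemma}

\begin{proof}
For $\mathbf{w}\in\Hb^4$ and $g\in\SL_2(\R)$, let $\Xi(g)$ be the mean over $\sigma\in\Gamma(N)\backslash\SL_2(\Z)$ of
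\[
(f_1|\sigma g)(w_1)\,\overline{(f_2|\sigma g)(w_2)\,(f_3|\sigma g)(w_3)}\,(f_4|\sigma g)(w_4).
\]
Define $\Xi_0(g)$ in the same way, with each $f_j|\sigma$ replaced by its constant term. Then $\Xi_0(g)\ll\Im(gi)^2$, and we may put
\[
\mathcal{I}(\mathbf{w})=\int_{\SL_2(\Z)\backslash\SL_2(\R)}\Big(\Xi(g)-\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\Xi_0(\gamma g)\Big)dg .
\]
The series converges absolutely and the integrand is $O(N^2)$, locally uniformly in $\mathbf{w}$. So $\mathcal{I}$ is holomorphic in $(w_1,\overline{w_2},\overline{w_3},w_4)$. Moreover, $w_{12}w_{43}\mathcal{I}$ is invariant under the diagonal action of $\SL_2(\R)$. On the real slice it is therefore a function $\mathcal{G}_\ff(\xi)$ of the cross ratio \eqref{eq:cross}.

Take $w_1=w_2=i$ and use the disc coordinates $\omega_j=(w_j-i)/(w_j+i)$. By rotation invariance, $w_{12}w_{43}\mathcal{I}$ is a power series in $\overline{\omega_3}\omega_4=1-1/\xi$ that converges in the unit disc. Hence $\mathcal{G}_\ff$ is holomorphic for $\Re\xi>\frac12$, and $w_{12}w_{43}\mathcal{I}=\mathcal{G}_\ff(\xi(\mathbf{w}))$ for all $\mathbf{w}$ near $(i,i,i,i)$. Exchanging $(f_2,w_2)$ with $(f_3,w_3)$ does not change $\mathcal{I}$. It follows that
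\begin{equation}\label{eq:sym}
\xi\,\mathcal{G}_\ff(\xi)=\mathcal{G}_{\ff^\vee}(1/\xi).
\end{equation}
In particular, $\mathcal{G}_\ff$ is also holomorphic for $|\xi-1|<1$.

On the real slice, $w_{12}w_{43}\Xi_0(g)$ is a multiple of $\Im(gw_1)\Im(gw_3)$, which is harmonic in each variable. Applying $\Delta$ in both variables, we obtain for $\xi\ge1$ that
\begin{align*}
\mathcal{D}^2\mathcal{G}_\ff(\xi)&=\int_{\Gamma(N)\backslash\SL_2(\R)}\Delta F_1(gw_1)\overline{\Delta F_2(gw_3)}\,dg\\
&=a(\ff)+\mathcal{D}^2\mathcal{H}_\ff(\xi).
\end{align*}
The function $\mathrm{l}(\xi)=\int_1^\xi\frac{\log v}{v-1}dv$ satisfies $\mathcal{D}^2\mathrm{l}=1$. The solutions of $\mathcal{D}^2f=0$ that are smooth at $1$ are spanned by $1$ and $\log\xi$. Therefore
\begin{equation}\label{eq:GH}
\mathcal{G}_\ff(\xi)=\mathcal{H}_\ff(\xi)+a(\ff)\,\mathrm{l}(\xi)+b\log\xi+c\qquad(\xi\ge1).
\end{equation}
In this range $\mathcal{H}_\ff\ll\|\Delta F_1\|\|\Delta F_2\|\ll N^{O(1)}$. Evaluating at $\xi=1$ and $\xi=2$ shows that $b,c\ll N^{O(1)}$.

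Suppose that $F_1=F_2$, so that $\mu_\ff\ge0$. By \eqref{eq:GH}, the Taylor series of $\mathcal{H}_\ff$ at $1$ converges for $|\xi-1|<1$. Since $\Phi_t$ has nonnegative coefficients in $1-\xi$, Tonelli's theorem shows that the integral defining $\mathcal{H}_\ff$ converges for $0<\xi<1$ and satisfies \eqref{eq:GH} there. By \eqref{eq:sym}, it is $O(N^{O(1)}\xi^{-1}\log^2(2/\xi))$. Taking $\xi=T^{-2}$ and using \eqref{eq:lower} proves the first assertion for positive measures, and hence in general.

Now \eqref{eq:sym} and \eqref{eq:GH} continue to the slit plane. They imply \eqref{eq:crossing}, because $\mathrm{l}(\xi)+\mathrm{l}(1/\xi)=\frac12\log^2\xi$ and $\mathrm{l}(\xi)=-\frac{\pi^2}6+O(|\xi\log\xi|)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:weyl}}

Let $\nu=\nu_\ff$ be the restriction of $t^{-1}\mu_\ff$ to $[1,\infty)$. We use a hat for the Laplace transform, so that $\hat\nu(\zeta)=\int e^{-t\zeta}d\nu(t)$. Put
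\[
U(T)=\sup_{\ff\in\mathcal{U}_N^4}\ \sum_{n\ge1}|\nu_\ff|([n,n+1))^2\,e^{-n/T}.
\]
This is finite and nondecreasing. We shall bound it in terms of itself at a smaller scale; compare Jutila's treatment of the twelfth moment \cite{Ju2}.

\begin{lemma}\label{lm:laplace}
There are absolute constants $C,G_0\geq1$, and a polynomial $P_\ff$ with the degree and coefficients described in Proposition~\ref{pr:weyl}, such that the measure $d\nu_0=d\nu-P_\ff(\log t)\,dt$ on $(0,\infty)$ satisfies
\[
\mathcal{J}(G)\coloneqq\int_{|\rho|\le1/G}|\hat\nu_0(T^{-1}+i\rho)|^2d\rho\prec G^{-1/2}+G^{-1}U(CT/G)
\]
for $G_0\le G\le T$.
\end{lemma}

\begin{proof}
We integrate \eqref{eq:abel} against $d\mu_\ff/\cosh\pi t$ and continue analytically to $\zeta=T^{-1}+i\rho$. The left side is $\hat\nu(\zeta)+O(N^{O(1)})$. On the right, we integrate from $\zeta$ to $\zeta+\frac14$ and then on to $\pi$. The second segment contributes $O(N^{O(1)})$. On the first, $\phi=\zeta+v$ with $0<v\le\frac14$, and
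\[
\frac{\sin\phi}{\sqrt{2(\cos\zeta-\cos\phi)}}=\frac{\phi\,(1+O(|\phi|^2))}{\sqrt{v(2\zeta+v)}}\ll\Big(\frac{|\phi|}v\Big)^{1/2}.
\]
We insert \eqref{eq:crossing} with $\xi=\sin^2\frac\phi2$. Up to an error $\prec1$, the polynomial term gives
\[
\int_0^\infty\frac{4p_\ff(2\log\frac{\zeta+v}2)\,dv}{(\zeta+v)\sqrt{v(2\zeta+v)}}
=\frac4\zeta\int_1^\infty\frac{p_\ff(2\log\frac{\zeta r}2)\,dr}{r\sqrt{r^2-1}}
=\int_0^\infty P_\ff(\log t)e^{-t\zeta}dt.
\]
The last equality defines $P_\ff$, and its quadratic coefficient is $4\pi a(\ff^\vee)$. The part of $\mathcal{H}_{\ff^\vee}(1/\xi)$ with $|t|<1$ is $\prec|\phi|^{3/4}$. Let $\mathcal{R}(\phi)$ be the part with $t\ge1$. Then
\begin{equation}\label{eq:nu0}
\hat\nu_0(\zeta)\prec|\zeta|^{-1/4}+\int_0^{1/4}v^{-1/2}|\zeta+v|^{-3/2}|\mathcal{R}(\zeta+v)|\,dv .
\end{equation}
The first term contributes $\prec G^{-1/2}$ to $\mathcal{J}(G)$.

Put $\beta=\tan\frac\phi4$ and $\vartheta=\frac\pi2-|\arg\beta|$. Then $|\beta|\asymp|\phi|$ and $\vartheta\asymp\Re\phi/|\phi|$. On a ray with $\arg\beta$ fixed, \eqref{eq:HC} gives
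\[
\mathcal{R}=\beta\sum_\pm\sum_{k\ge0}\beta^{4k}\int c_k^\pm(t)\,|\beta|^{\pm2it}\,d\nu_{\ff^\vee}(t),\qquad c_k^\pm(t)\ll t^{1/2}e^{-2\vartheta t}.
\]
If $v\ge1/G$, then $\vartheta\gg1$ and $\mathcal{R}\prec|\phi|$. This range contributes $\prec1$ to \eqref{eq:nu0}. In general, Gallagher's mean value inequality on a dyadic segment of the ray yields
\[
\int\Big|\frac{\mathcal{R}}\beta\Big|^2\frac{d|\beta|}{|\beta|}\ll\sum_{n\ge1}ne^{-4\vartheta n}|\nu_{\ff^\vee}|([n,n+1))^2\ll\vartheta^{-1}U(1/\vartheta).
\]
Let $0<x\le r\ll1/G$. Integrating over $\vartheta\asymp x/r$, we find that the area integral of $|\mathcal{R}|^2$ over the region $\Re\phi\asymp x$, $|\phi|\asymp r$ is $\ll r^4U(O(r/x))$. The sub-mean value inequality on discs of radius $x/2$ then gives
\[
\int_{\Re\phi=x,\ |\phi|\asymp r}|\phi|^{-3}|\mathcal{R}(\phi)|^2|d\phi|\ll\frac rx\,U(O(r/x)).
\]
Take $x=T^{-1}+v$ with $v\le1/G$, and sum over dyadic $r$. The result is $\ll(Gx)^{-1}U(CT/G)$. Since $\int_0^{1/G}v^{-1/2}(T^{-1}+v)^{-1/2}dv\ll\log T$, Minkowski's inequality in \eqref{eq:nu0} completes the proof.
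\end{proof}

\begin{lemma}\label{lm:U}
We have $U(T)\prec T$.
\end{lemma}

\begin{proof}
Up to an absolute constant, we may restrict the supremum to positive $\nu$. Fix a Schwartz function $k\ge0$, with $k\ge1$ on $[-2,2]$, whose Fourier transform is supported in $[-1,1]$. For $G_0\le G\le T$, positivity and Plancherel's theorem give
\begin{align*}
G\sum_n\nu([n,n+1))^2e^{-n/T}&\ll\int\Big(\int k\Big(\frac{s-t}G\Big)e^{-t/2T}d\nu(t)\Big)^2ds\\
&\ll G^2\int_{|\rho|\le1/G}|\hat\nu(\tfrac1{2T}+i\rho)|^2d\rho .
\end{align*}
We have $\hat\nu(\zeta)-\hat\nu_0(\zeta)\prec|\zeta|^{-1}$. By Lemma~\ref{lm:laplace}, for any $T_0$ there is therefore $K\ll(N\log T_0)^{O(1)}$, with $K\ge G_0$, such that
\[
U(T)\le K\big(GT+U(2CT/G)\big)\qquad(G_0\le G\le T\le T_0).
\]
Choose $G=4CK$. Then
\[
\frac{U(T)}T\le4CK^2+\frac12\cdot\frac{U(T/2K)}{T/2K}.
\]
We iterate from $T_0$ until the argument falls below $G$. There $U\ll(NG)^{O(1)}$ by Lemma~\ref{lm:crossing}.
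\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:weyl}]
The two lemmas give $\mathcal{J}(G)\prec G^{-1/2}+TG^{-2}$. This bound is preserved by bounded linear combinations. By polarisation we may therefore assume that $\nu\ge0$.

Let $I\subseteq[T,2T]$ and $G_0\le H\le T$. Let $B^-\le1_I\le B^+$ be the Beurling--Selberg functions with Fourier transforms supported in $[-1/H,1/H]$. They differ from $1_I$ by $O((1+\operatorname{dist}(t,\partial I)/H)^{-2})$, and their Fourier transforms are $O(H+\min(|I|,|\rho|^{-1}))$. By positivity,
\[
\int_Ie^{-t/T}d\nu_0\prec H+\sum_\pm\Big|\int B^\pm(t)e^{-t/T}d\nu_0(t)\Big|.
\]
Take $H=T^{1/3}$. By Fourier inversion and the Cauchy--Schwarz inequality on dyadic ranges of $\rho$, the right side is
\[
\prec H+\max_{H\le G'\le T}(G'\mathcal{J}(G'))^{1/2}\prec H+T^{1/4}+(T/H)^{1/2}\ll T^{1/3}.
\]
Since $E(I)=\int_It\,d\nu_0$, the first bound follows by partial summation.

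Next take $I=(s,s+G]$ and $H=G_0$. By Plancherel's theorem in $s$,
\[
\int_T^{2T-G}\Big|\int_Ie^{-t/T}d\nu_0\Big|^2ds\prec T+\max_{G_0\le G'\le G_0G}G'^2\mathcal{J}(G')\prec T .
\]
On $I$, we have $te^{t/T}=se^{s/T}+O(G)$. By the first bound, this error term contributes $\prec G(G+T^{1/3})\ll T$ to $E(I)$. The second bound follows.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:thin}}

We begin with the Eisenstein spectrum. We unfold $\Delta\Theta$ against the Eisenstein series of each cusp, using \eqref{eq:cusp} and $|\Gamma(\frac12+it)|^2\cosh\pi t=\pi$. This shows that the continuous part of $\mu$ has density $\ll\max_\sigma|Z_\sigma(\frac12+it)|^2$, where $Z_\sigma$ is the meromorphic continuation of
\[
Z_\sigma(s)=\sum_{\gamma\ne0,\ \det\gamma=0}c_\sigma(\gamma)Q_+(\gamma)^{-s}.
\]
Write $q\gamma=mv_1v_2^{\mathrm{t}}$, with $m\in\mathbb{N}$ and primitive $v_1,v_2\in\Z^2$. Then $Q_+(\gamma)$ is proportional to $m^2Q_1(v_1)Q_2(v_2)$ for positive definite integral binary forms $Q_1,Q_2$. We split all variables into classes modulo $q^2$ and remove the primitivity conditions by M\"obius inversion. The Dirichlet series in $m$ and in the M\"obius variables are evaluated at $1+2it$, so they are $O(t^\epsilon)$.

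What remains is a product of two Dirichlet series attached to fixed forms of weight one. Each of them has mean square $O(T^{1+\epsilon})$ over $[T,2T]$, by the approximate functional equation. Each is also $O(T^{1/2-\delta_1})$ for some $\delta_1>0$, by decomposition into newforms and subconvexity for $\mathrm{GL}_1$ and $\mathrm{GL}_2$ \cite{MV}. The Eisenstein spectrum therefore has measure $O(T^{2-\delta_1})$.

For dihedral representations we use amplification. Let $k_T\ge0$ be the heat kernel with Selberg transform $e^{-t^2/T^2}$. It is shown in \cite[Section~4]{AH} that, for a CM point $z$,
\[
\frac1{\sqrt\ell}\sum_{\gamma\in\Mat_2(\Z),\ \det\gamma=\ell}k_T(u(\gamma z,z))\ll(\ell T)^\epsilon\Big(\frac{T^2}{\sqrt\ell}+\sqrt\ell\Big).
\]
By positivity, the same bound holds for the sum over $\gamma\in R$. Fix a quadratic character $\chi$ modulo $q$, and let $\mathcal{P}$ be the set of primes $p\in[L,2L]$ with $\chi(p)=-1$. The operator $\sum_{p\in\mathcal{P}}T_{p^2}$ acts by $-\sharp\mathcal{P}$ on the representations that are dihedral with respect to $\chi$. We insert its square into the pretrace formula and take $L=T^{2/3}$. Summing over $\chi$, we obtain
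\[
\sum_{\pi\text{ dihedral},\ t_\pi\le2T}V_\pi(z)\ll T^\epsilon\Big(\frac{T^2}L+L^2\Big)\ll T^{4/3+\epsilon}.
\]
The mean square bound for $E_1$ in \eqref{eq:twist}, with $G=1$, gives $\sum_{t_\pi\le2T}V_\pi(z)^4\ll T^{3+\epsilon}$. By H\"older's inequality and \eqref{eq:known}, the dihedral representations have measure
\[
\ll T^\epsilon\,(T^{4/3})^{2/3}(T^3)^{1/3}=T^{17/9+\epsilon}.
\]
This completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{ABK} A.~Adve, J.~Bonifacio, P.~Kravchuk, D.~Maz\'a\v{c}, S.~Pal, A.~Radcliffe, and G.~Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, arXiv:2508.20576.
\bibitem{AH} E.~Assing and P.~Humphries, \emph{Spectral fourth moments of Hecke--Maa\ss{} cusp forms}, arXiv:2607.13518.
\bibitem{BR} J.~Bernstein and A.~Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).
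\bibitem{BJN} V.~Blomer, S.~Jana, and P.~D.~Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023).
\bibitem{Ch} F.~Chamizo, \emph{Correlated sums of $r(n)$}, J. Math. Soc. Japan 51 (1999).
\bibitem{EMM} A.~Eskin, G.~Margulis, and S.~Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005).
\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
\bibitem{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem{HT} P.~Humphries and J.~Thorner, \emph{Zeros of Rankin--Selberg $L$-functions in families}, arXiv:2103.05634.
\bibitem{Iv} A.~Ivi\'c, \emph{On the moments of Hecke series at central points}, Funct. Approx. Comment. Math. 30 (2002).
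\bibitem{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{IS} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{Ju1} M.~Jutila, \emph{The fourth moment of central values of Hecke series}, in: Number theory (Turku, 1999), de Gruyter, 2001.
\bibitem{Ju2} M.~Jutila, \emph{The twelfth moment of central values of Hecke series}, J. Number Theory 108 (2004).
\bibitem{KNS} I.~Khayutin, P.~D.~Nelson, and R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.
\bibitem{KS} I.~Khayutin and R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.
\bibitem{Kim} H.~H.~Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix~2 by H.~H.~Kim and P.~Sarnak, J. Amer. Math. Soc. 16 (2003).
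\bibitem{KM} E.~Kowalski and P.~Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).
\bibitem{KMP} P.~Kravchuk, D.~Maz\'a\v{c}, and S.~Pal, \emph{Automorphic spectra and the conformal bootstrap}, arXiv:2111.12716.
\bibitem{LLY} Y.-K.~Lau, J.~Liu, and Y.~Ye, \emph{A new bound $k^{2/3+\varepsilon}$ for Rankin--Selberg $L$-functions for Hecke congruence subgroups}, Int. Math. Res. Pap. (2006).
\bibitem{Li} X.~Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem{MV} P.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Ra} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).
\bibitem{Sa} A.~Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017).
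\bibitem{Sh} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).
\bibitem{St} R.~S.~Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem III}, arXiv:2311.16255.
\bibitem{Wang} Z.~Wang, \emph{Weyl bounds for $\mathrm{GL}_2\times\mathrm{GL}_2$ Rankin--Selberg $L$-functions via short spectral moments}, arXiv:2610.27804.
\bibitem{Yo} M.~P.~Young, \emph{A note on the sup norm of Eisenstein series}, Q. J. Math. 69 (2018).
\bibitem{Za} D.~Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\end{thebibliography}

\end{document}
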